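\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\B{\mathcal B}
\def\HH{\mathcal H}
\def\OO{\mathcal O}
\def\RR{\mathcal R}
\def\He{\mathbf H}
\def\dd{\partial}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\centerline{\LARGE\bf Factorization of the Hecke operator}
\vskip 0.4cm
\centerline{\LARGE\bf and the compactness conjecture for $PGL(2)$}
\vskip 1cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.} Etingof, Frenkel and Kazhdan conjectured that the Hecke
operators of the analytic Langlands correspondence are compact. We prove this
for $PGL(2)$ on every curve of genus $g\ge2$, with any number of parabolic
points, over any local field of characteristic zero. The Hecke operator is
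written as a product of two bounded operators, one for each end of a Hecke
modification. For complex curves we also derive a Wronskian relation. It shows
that the Hecke operators have no common kernel and that each joint eigenvalue
defines an oper with real monodromy. Without parabolic points, the norm of the
Hecke operator is given by the hyperbolic metric of the curve.

{\small\tableofcontents}

\section{Introduction}

In the analytic Langlands correspondence~\cite{EFK1,EFK2}, automorphic functions
are square-integrable half-densities on the moduli space of bundles on a curve $X$
over a local field $F$. For $PGL(2)$ the bundles are $\P^1$-bundles $P\to X$.
The Hecke operators are the powers of
$$
(\He_x\psi)(P)=\int_{s\in P_x(F)}\psi(P^s),
$$
where $P^s$ is the elementary modification of $P$ at a point $s$ of the fibre
$P_x$. For $F=\C$ this is a Baxter Q-operator of the quantum Hitchin system, with
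spectral parameter $x\in X$. The spectral theory rests on the
\emph{compactness conjecture} of~\cite{EFK2}: the Hecke operators extend to
commuting compact normal operators with no common kernel. For $g\ge2$ even their
boundedness was, to our knowledge, open. The difficulty is that a modification of
a stable bundle can be unstable.

We approach the problem by a factorization resembling the one which S.~Derkachov used for the XXX spin
chain~\cite{Der}. There the R-matrix, which exchanges two pairs of parameters, is
split into two $\RR$-operators, each of which moves one pair and keeps the
other. The Q-operator splits accordingly, and at the points of degeneracy a
factor becomes the identity.

A Hecke modification also has two ends, a bundle $P_-$ of odd degree and a bundle
$P_+$ of even degree. Either end can be moved along a projective line while the
other is kept. We attach one operator to each end and obtain
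$$
\He_x=\RR_+^*\,\RR_-\qquad\hbox{on bundles of odd degree}.
$$
The weights are chosen so that $\RR_+$ is a contraction. The bound on $\RR_-$
is then a bound on an integral over a surface, the space of two consecutive
modifications of a stable odd bundle. The integrand has finitely many singular
points, and we show that they are integrable. The point of degeneracy is the
chain in which the second modification undoes the first. For $F=\C$ it
contributes the identity operator to a Wronskian relation.

Let $X$ have genus $g\ge2$, let $F$ have characteristic zero, and let
$S\subset X(F)$ be a finite set of parabolic points. We prove the following
properties of the operators $\He_x$, $x\in X(F)\setminus S$.
\begin{itemize}
\item They are bounded, self-adjoint and commute with each other
(Proposition~\ref{bounded}).
\item They are compact (Proposition~\ref{compact}).
\end{itemize}
For $F=\C$ there are further properties (Propositions~\ref{spectrum}
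and~\ref{norm}).
\begin{itemize}
\item The common kernel is zero, and the Hilbert space is an orthogonal sum of
finite-dimensional joint eigenspaces.
\item Each joint eigenvalue $\beta(x)$ obeys
$$
\dd_x\beta\,\dd_{\bar x}\beta-\beta\,\dd_x\dd_{\bar x}\beta=\pi^2
$$
and defines an oper with real monodromy on $X\setminus S$.
\item If $S=\emptyset$ and $x$ is a uniformizing coordinate in the unit disc, then
$$
\|\He_x\|=\pi\,(1-|x|^2).
$$
\end{itemize}
Thus the whole compactness conjecture holds for $PGL(2)$ on complex curves of
genus $g\ge2$.

Quantization of the Hitchin system by real opers was proposed by
J.~Teschner~\cite{T}. A relation between Baxter and Hecke operators appeared
in~\cite{GLO} for the Toda chain. The compactness conjecture for $PGL(2)$ was
proved in genus zero in~\cite{EFK3}, and in genus one over $\C$ by
D.~Klyuev~\cite{Kl}. From~\cite{EFK3} we take the idea of deducing compactness
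from the absolute continuity of a high power of the operator. The link between
the largest eigenvalue and uniformization also appears there, in genus zero.
The oper equation for Hecke operators was derived by another method
in~\cite{EFK2}, where its spectral consequences are conditional on compactness.

In higher genus the closest work known to us is that of D.~Kazhdan and
A.~Polishchuk~\cite{KP} on the Schwartz spaces of~\cite{BK}. Over
non-archimedean fields they proved that Schwartz half-densities are bounded on
the moduli space of stable odd bundles, for genus two and for non-hyperelliptic
curves of genus three. The expectation of uniform bounds on this space is theirs.
Proposition~\ref{schwartz} gives such a bound in every genus, for curves with a
rational point. Our geometric tools are classical: Hecke curves~\cite{NR},
Langton's modification~\cite{La} and maximal subbundles~\cite{LN}.

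Section 2 contains the definitions and the standard facts. The factorization is
obtained in Section 3 and compactness in Section 4. Section 5 treats complex
curves, and Section 6 lists what remains open.

\section{Bundles, chains of modifications and the Hecke operator}

The curve $X$ is smooth, projective and geometrically connected. Fix a Haar
measure on $F$ and let $|\cdot|_F$ be its module. For $F=\C$ we take Lebesgue
measure, and $|z|_F=|z|^2$. For a line bundle $L$ with transition functions
$g_{ij}$, the real line bundle $|L|^s$ has transition functions $|g_{ij}|_F^s$.

Let $\B$ be the stack of $\P^1$-bundles $P$ on $X$ with a marked point in each
fibre over $S$. It is smooth, and its canonical bundle is
$$
K=\det R\Gamma(X,\ad P),
$$
where $\ad P$ is the sheaf of infinitesimal automorphisms which fix the marked
points. Over $\bar F$ we have $P=\P(E)$ with $E$ of rank two. The parity of
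$\deg E$ splits $\B$ into the odd part $\B_-$ and the even part $\B_+$.
Stability will always mean stability of $E$, regardless of the marked points.
Let $\B^\circ$ be the dense open set on which the underlying $\P^1$-bundle is
stable and has no automorphisms. It is a smooth variety, and the Hilbert space is
$$
\HH=L^2\bigl(\B^\circ(F),|K|^{1/2}\bigr)=\HH_-\oplus\HH_+ .
$$
It does not change when $\B^\circ$ is replaced by another dense open subvariety.

Fix $x\in X(F)\setminus S$ and a local coordinate $t$ centred at $x$. Let $Z$ be
the stack of modifications $(P,P')$ at $x$. In terms of vector bundles,
$E'\subset E$ and $E/E'$ has length one and is supported at $x$. The two
projections $p,p':Z\to\B$ are conic bundles, and $P$, $P'$ have opposite parity.
Put $\mathcal N=\ad P\cap\ad P'$. The tangent lines to the fibres of $p$ and $p'$ are
$$
T=\ad P/\mathcal N,\qquad T'=\ad P'/\mathcal N ,
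$$
and they are dual to each other under the pairing
\begin{equation}\label{pairing}
(a,b)\mapsto \mathop{\rm Res}\nolimits_x\tr(ab)\,dt .
\end{equation}
Since $K_Z=\det R\Gamma(X,\mathcal N)=p^*K\otimes T^{-1}=p'^*K\otimes T'^{-1}$, we obtain
\begin{equation}\label{iso}
p'^*K\simeq p^*K\otimes T^{-2},\qquad K_Z^2\simeq p^*K\otimes p'^*K .
\end{equation}
By the first formula a half-density $\psi(P')$ can be integrated along the fibres
of $p$. This defines $\He=\He_x$, as in~\cite{EFK2}. By the second,
$$
\langle\He\psi,\phi\rangle=\int_{Z(F)}\overline{\phi(P)}\,\psi(P'),
$$
so that $\He$ is formally symmetric. For nonnegative half-densities all these
integrals make sense, with the value $+\infty$ allowed. Under a change of $t$ the
operator $\He_x$ transforms as a section of $|K_X|^{-1/2}$.

A \emph{chain} of length $n$ is a sequence $(P_0,\dots,P_n)$ of modifications at
$x$. The chains with given $P_0$ form a tower of conic bundles $C_n(P_0)$, which
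is smooth, projective and geometrically irreducible. For a function $0\le h\le1$
on chains put
$$
(\He^n[h]\psi)(P_0)=\int_{C_n(P_0)(F)}h\cdot\psi(P_n).
$$
Then $\He^n[1]=\He^n$. The formal adjoint of $\He^n[h]$ is $\He^n[h^{\rm r}]$,
where $h^{\rm r}$ is the value of $h$ on the reversed chain. For even $n$ and a
positive half-density $\Psi$ on $\B_-$, Schur's test reads
\begin{equation}\label{schur}
\He^n[h]\Psi\le a\Psi,\quad \He^n[h^{\rm r}]\Psi\le b\Psi
\quad\Longrightarrow\quad\|\He^n[h]\|_{\HH_-}\le\sqrt{ab}.
\end{equation}

Parabolic points do not increase norms. Indeed, a modification at $x$ identifies
the fibres of the two bundles over $S$. Taking the $L^2$-norm of $\psi$ along
$\prod_{y\in S}P_y(F)$ gives a half-density on the moduli space without marked
points. If $h$ does not depend on the marked points, Minkowski's inequality yields
\begin{equation}\label{mink}
\|\He^n[h]\|_{S}\le\|\He^n[h]\|_{S=\emptyset}.
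\end{equation}

We shall use the following standard facts, stated for $S=\emptyset$. The moduli
space $M$ of stable rank two bundles with determinant $\OO(x)$ is smooth and
projective, and $K_M^{-1}$ is ample~\cite{Ra}. The stack of stable odd
$\P^1$-bundles is $[M/J_2]$, where $J_2$ is the group of 2-torsion points of the
Jacobian~\cite{BLS}. Its complement in $\B_-$ has codimension $g$.

The set $H^1(F,J_2)$ is finite. Let $Y$ be the disjoint union of the
corresponding twists of $M$. Then $Y(F)$ is a compact manifold, and
$Y(F)/J_2(F)$ is the set of isomorphism classes of stable odd bundles over $F$.
When $S\neq\emptyset$ we add the marked points to $Y$, which remains projective.
Let $Y_n\to Y$ be the family of chains of length $n$ starting at the points of
$Y$. A continuous function on these chains means a continuous $J_2(F)$-invariant
function on $Y_n(F)$.

Choose a continuous family $\nu_y$ of positive smooth measures on the fibres of
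$Y_n(F)\to Y(F)$. Suppose that a compact set $D\subset Y_n(F)$ has measure zero
in every fibre, and let $D^\delta$ be its closed $\delta$-neighbourhood in an
invariant metric. The functions $\nu_y(D^\delta)$ are upper semicontinuous in $y$
and decrease to zero with $\delta$. By Dini's theorem,
\begin{equation}\label{dini}
\lim_{\delta\to0}\ \sup_y\nu_y(D^\delta)=0 .
\end{equation}

\section{Factorization of the Hecke operator}

In view of~(\ref{mink}) we take $S=\emptyset$ in this Section. Since $K_M^{-1}$
is ample, for some $k$ there are sections $\theta_1,\dots,\theta_l$ of $K^{-k}$
on $[M/J_2]$ without common zeros. They extend to $\B_-$ because $g\ge2$. The
weights attached to the two ends of a modification are
$$
\psi_-=\Bigl(\max_i|\theta_i|_F\Bigr)^{-1/2k}\quad\hbox{on }\B_-,\qquad
\psi_+=\He\psi_-\quad\hbox{on }\B_+ .
$$
The half-density $\psi_-$ is positive and continuous on $Y(F)$, so it lies in
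$\HH_-$. Every modification of a stable even bundle is stable. Hence $\psi_+$ is
finite on stable bundles.

We first find the singularity of $\psi_-$ along the largest unstable stratum.
Normalize odd bundles by $\deg E=1$. Let $\mathcal V\subset\B_-$ be the open
substack on which $E$ has no line subbundle of degree greater than one. Let
$\mathcal U$ be the stack of pairs $L\subset E$ with $E\in\mathcal V$ and
$\deg L=1$. It is proper over $\mathcal V$, the subbundle $L$ is unique, and
$H^0(L^{-1}\otimes E/L)=0$. So $\mathcal U$ is a closed substack of $\mathcal V$,
and its complement is the stable locus.

\begin{prop}\label{pole}
Let $V$ be an $F$-variety with a map to $\mathcal V$. Let $f$ be a function in the
ideal of the preimage of $\mathcal U$. Then the section $|f|_F\,\psi_-$ of
$|K|^{1/2}$ is locally bounded on $V(F)$.
\end{prop}
It is enough to show that $f^{2k}$ is integral over the ideal $(\theta_i)$, since
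an equation of integral dependence gives $|f|_F^{2k}\le C\max|\theta_i|_F$
locally. By the valuative criterion for integral dependence~\cite{HS} we may
test this on arcs. So let $\mathcal E$ be a bundle on $X$ over
$R=\bar F[[\varpi]]$ whose special fibre lies in $\mathcal U$ and whose generic
fibre is stable. Let $m$ be the order of contact of this arc with $\mathcal U$.
We shall prove that
\begin{equation}\label{order}
\min_i\mathop{\rm ord}\theta_i(\mathcal E)=2km .
\end{equation}

Write the special fibre as an extension $0\to L\to E\to N\to0$ with
$\deg L=1$ and $\deg N=0$. By the definition of $m$, the subbundle $L$ extends
to a subbundle $L_m$ of $\mathcal E/\varpi^m$ and does not extend modulo
$\varpi^{m+1}$. Let $N_m$ be the quotient of $\mathcal E/\varpi^m$ by $L_m$, and
put
$$
\widetilde{\mathcal E}=\ker(\mathcal E\to N_m).
$$
Choose local bases $e_1,e_2$ of $\mathcal E$ such that $e_1$ spans $L_m$. Then
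$e_1,\varpi^me_2$ are local bases of $\widetilde{\mathcal E}$. On overlaps
$e_1'=ae_1+\varpi^mce_2$. The class of $c$ in $H^1(L^{-1}N)$ is the obstruction
to extending $L_m$, so it is nonzero. It is also the class of the extension
$0\to N\to\widetilde E\to L\to0$, where $\widetilde E$ is the special fibre of
$\widetilde{\mathcal E}$. A line subbundle of $\widetilde E$ of positive degree
would split this extension. Hence $\widetilde E$ is stable, and
$\min_i\mathop{\rm ord}\theta_i(\widetilde{\mathcal E})=0$.

The bundles $\mathcal E$ and $\widetilde{\mathcal E}$ have the same generic fibre,
so they define two lattices in the same line $K$. The quotients of
$\ad\mathcal E$ and $\ad\widetilde{\mathcal E}$ by their intersection are
$L_m^{-1}N_m$ and $N_m^{-1}L_m$. Their Euler characteristics, counted by length
over $R$, are $-mg$ and $m(2-g)$. Therefore
$K_{\mathcal E}=\varpi^{2m}K_{\widetilde{\mathcal E}}$, and~(\ref{order}) follows.

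Next we describe how two modifications of a stable bundle meet this stratum.

\begin{prop}\label{base}
Let $P_0$ be a stable odd bundle over $\bar F$. The map $C_2(P_0)\to\B_-$ takes
values in $\mathcal V$. The preimage of $\mathcal U$ is a finite scheme whose
tangent spaces have dimension at most one.
\end{prop}
Write a chain as $E\subset E_1\supset E_2$, with degrees $1,2,1$. All line
subbundles of $E$ have degree at most zero, and $E_1(-x)\subset E$. So the line
subbundles of $E_1$ and $E_2$ have degree at most one, which proves the first
assertion.

The preimage of $\mathcal U$ is the scheme of triples $(E_1,E_2,L)$, where
$L\subset E_2$ has degree one. By the degree bounds, $L$ is a subbundle of $E_1$,
it is not contained in $E$, and $L(-x)$ is a subbundle of $E$. Consequently
$$
E_1=E+L,\qquad E_2=E_1(-x)+L .
$$
By Nakayama's lemma these equalities hold in families as well. Thus
$L\mapsto L(-x)$ is a monomorphism into the projective scheme $W$ of line
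subbundles $N\subset E$ of degree zero. The tangent space of $W$ at $N$ is
$H^0(N^{-1}\otimes E/N)$. This line bundle has degree one, so the dimension is at
most one.

It remains to see that $W$ is finite. For distinct $N,N'\in W$ the map
$N\oplus N'\to E$ is injective, and its determinant vanishes at one point $z$.
Hence
\begin{equation}\label{NN}
\det E\otimes N^{-1}\otimes N'^{-1}\simeq\OO(z).
\end{equation}
If $N\simeq N'$, a nonzero linear combination of the two embeddings vanishes at
$z$, contrary to stability. So $W\to\Pic^0X$ is injective on points. Suppose that
its image contains an irreducible curve $\Gamma$. By~(\ref{NN}), for every
$N'\in\Gamma$ the curve $\det E\otimes N'^{-1}\otimes\Gamma^{-1}$ coincides with
$X\subset\Pic^1X$. Then infinitely many translations preserve $X$. This is
impossible, since a curve of genus $g\ge2$ has finitely many automorphisms.

\begin{prop}\label{integr}
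Define the function $\rho$ on $Y_2(F)$ by $\psi_-(P_2)=\rho\,\psi_-(P_0)\,\nu_y$.
There is $\epsilon>0$ such that
$$
\sup_{y\in Y(F)}\int\rho^{1+\epsilon}\,d\nu_y<\infty .
$$
In particular, for some constant $C_0$,
\begin{equation}\label{main}
\He\psi_+=\He^2\psi_-\le C_0\,\psi_- .
\end{equation}
\end{prop}
Since $Y_2(F)$ is compact, we may work near one of its points, lying over some
$y_0$. If $P_2$ is stable at this point, then $\rho$ is continuous there.
Otherwise consider the ideal of the preimage of $\mathcal U$. By
Proposition~\ref{base} it contains a function $u$ with nonzero differential along
the fibre. Complete $u$ to analytic coordinates $(y,u,v)$, with $u=v=0$ at our
point. The same Proposition shows that the ideal contains a function $f$ such that
$f(y_0,0,v)$ is not identically zero. By the Weierstrass preparation theorem,
$f(y,0,v)$ is a unit times a monic polynomial $w_y(v)$ of some degree $r\ge1$.
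Proposition~\ref{pole}, applied to $u$ and $f$, gives
$$
\rho\le\frac{C}{\max\bigl(|u|_F,|w_y(v)|_F\bigr)}
\le C\,|u|_F^{-1+\frac1{2r}}\,|w_y(v)|_F^{-\frac1{2r}}
\le C\,|u|_F^{-1+\frac1{2r}}\sum_{i=1}^r|v-v_i(y)|_F^{-\frac12},
$$
where $v_i(y)\in\bar F$ are the roots of $w_y$. Each root can be replaced by a
nearest point of $F$ at the cost of a constant factor. Both exponents are greater
than $-1$. Hence $\rho^{1+\epsilon}$ is integrable in $(u,v)$, uniformly in $y$,
for small $\epsilon$.

We can now define the two factors. Let $Z_-$ be the component of $Z$ formed by the
pairs $(P_-,P_+)$ with $P_\pm\in\B_\pm$. By~(\ref{iso}) the product
$\mu=\psi_-(P_-)\psi_+(P_+)$ is a measure on $Z_-(F)$. Put
$$
\RR_\pm:\HH_\pm\to L^2(Z_-(F),\mu),\qquad
\RR_\pm\phi=\frac{\phi(P_\pm)}{\psi_\pm(P_\pm)} .
$$
The weight $\psi_+$ vanishes only where the conic $P_x$ has no $F$-points, and
such bundles do not occur in $Z_-(F)$.

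\begin{prop}\label{bounded}
For $S=\emptyset$ we have $\|\RR_+\|\le1$ and $\|\RR_-\|\le\sqrt{C_0}$, and
\begin{equation}\label{fact}
\He\big|_{\HH_-}=\RR_+^*\RR_-,\qquad \He\big|_{\HH_+}=\RR_-^*\RR_+ .
\end{equation}
For every $S$ the operators $\He_x$ are bounded, self-adjoint and commute with
each other.
\end{prop}
Integrate first over the end on which $\RR_\pm\phi$ does not depend. This gives
$$
\|\RR_+\phi\|^2=\int_{\psi_+>0}|\phi|^2\,\frac{\He\psi_-}{\psi_+}\le\|\phi\|^2,
\qquad
\|\RR_-\phi\|^2=\int|\phi|^2\,\frac{\He\psi_+}{\psi_-}\le C_0\|\phi\|^2 .
$$
In the scalar product $\langle\RR_-\phi_-,\RR_+\phi_+\rangle$ the weights cancel,
and what remains is $\langle\He\phi_-,\phi_+\rangle$. This proves~(\ref{fact}).
Boundedness for any $S$ follows from~(\ref{mink}), and a bounded symmetric
operator is self-adjoint. For $x\neq x'$ both $\He_x\He_{x'}$ and $\He_{x'}\He_x$
are integrals over $P_x\times P_{x'}$. Their integrands coincide, because the
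isomorphisms~(\ref{iso}) at the two points are built from sheaves with disjoint
supports. Fubini's theorem gives commutativity.

\section{Long chains and compactness}

We return to an arbitrary set $S$ and put $\kappa=\deg K_X(S)=2g-2+|S|$.

\begin{prop}\label{subm}
For every $P_0\in\B(\bar F)$ and all large $n$, the map $C_n(P_0)\to\B$ which sends
a chain to $P_n$ is smooth on a dense open set. If $P_0$ is stable and odd, any
$n\ge3\kappa+6$ is large enough.
\end{prop}
As $C_n(P_0)$ is irreducible, it suffices to find one chain at which the
Kodaira--Spencer map is surjective. Let $P_0=\P(E)$ and let $d$ be the largest
degree of a line subbundle of $E$. Choose a line subbundle $L\subset E$ and an
integer $n$ with
\begin{equation}\label{degrees}
\deg E-\deg L>d+\kappa,\qquad n>\deg E-2\deg L+\kappa .
\end{equation}
For stable $E$ of degree one we can take $\deg L=-\kappa-2$. Indeed,
$E\otimes L^{-1}$ is then globally generated, so its general section has no zeros.

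Consider the chain $E_i=L+E(-ix)$. The automorphisms of $E$ on the formal disc at
$x$ act on $C_n(P_0)$. They produce the space of tangent vectors
$(\ad P_0+\ad P_n)/\ad P_n$, which maps to $H^1(\ad P_n)$ by the connecting
homomorphism. The cokernel is $H^1(\ad P_0+\ad P_n)$. By Serre duality its dual
embeds in the space of traceless maps $\Phi:E\to E\otimes K_X(S)$ which also
preserve $E_n$ near $x$.

For such $\Phi$ the induced map $L\to(E/L)\otimes K_X(S)$ vanishes to order $n$ at
$x$. By the second inequality in~(\ref{degrees}) it is zero. So $\Phi$ acts on $L$
by some $\lambda\in H^0(K_X(S))$, and $\Phi-\lambda$ factors through a map
$E/L\to E\otimes K_X(S)$. By the first inequality this map is zero too. Thus
$\Phi$ is scalar and traceless, and $\Phi=0$.

\begin{prop}\label{compact}
The operator $\He_x$ is compact.
\end{prop}
Let $\mathbf T$ be the restriction of $\He^2$ to $\HH_-$. The operator $\He$
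exchanges $\HH_-$ and $\HH_+$ and is self-adjoint. So it is enough to prove that
some power of $\mathbf T$ is compact. We cut off the singular chains in two steps.

First take $S=\emptyset$ and let $D\subset Y_2(F)$ be the set of chains with
unstable $P_2$. It is compact and finite in each fibre. Choose a continuous
$0\le f\le1$ which is zero near $D$ and equals one outside $D^\delta$.
Proposition~\ref{integr}, H\"older's inequality and~(\ref{dini}) give
$$
\He^2[1-f]\,\psi_-\le a_\delta\,\psi_-,\qquad a_\delta\to0\quad\hbox{as }\delta\to0 .
$$
The reversed operator is dominated by $\He^2$, which obeys~(\ref{main}). By
(\ref{schur}) and~(\ref{mink}), for every $S$,
$$
\bigl\|\mathbf T-\He^2[f]\bigr\|_{\HH_-}\le\sqrt{a_\delta C_0}\to0 .
$$
Fix an even $n\ge3\kappa+6$. It remains to prove that $(\He^2[f])^{n/2}$ is
compact on $\HH_-$ for each such $f$.

This power equals $\He^n[h]$, where $h$ is the product of the values of $f$ on the
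consecutive pieces of the chain. The function $h$ is continuous and has compact
support in the open set $\Omega$ of chains for which $P_0,P_2,\dots,P_n$ are all
stable. Reversal of chains is an automorphism of $\Omega$. Let $D_1\subset\Omega$
be the closed set on which either $P_n\notin\B^\circ$ or the map of
Proposition~\ref{subm} is not smooth. By that Proposition, $D_1$ lies in a proper
subvariety of each $C_n(P_0)$. So it has measure zero in every fibre. Let $D_2$ be
the reversal of $D_1$.

By a partition of unity write $h=h_0+h_1+h_2$ with continuous $h_i\ge0$. Here
$h_1$ and $h_2$ are supported in small neighbourhoods of $D_1$ and $D_2$, and the
support of $h_0$ avoids both sets. Apply~(\ref{schur}) to $h_1$, with a positive
continuous half-density $\Psi$ on $Y(F)$. On the supports of $h$ and $h^{\rm r}$
the density $\Psi(P_n)/\Psi(P_0)$ is bounded by a multiple of $\nu_y$. Hence $b$
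stays bounded, while $a$ tends to zero by~(\ref{dini}) as the neighbourhood
shrinks. So $\|\He^n[h_1]\|$ can be made arbitrarily small. Passing to the adjoint
gives the same for $h_2$.

On the support of $h_0$ both ends of the chain lie in $\B^\circ$, and the map
sending a chain to $(P_0,P_n)$ is a submersion. Integration along its fibres
shows that $\He^n[h_0]$ has a continuous compactly supported kernel on
$\B^\circ(F)\times\B^\circ(F)$. It is therefore a Hilbert--Schmidt operator, and
the proof is complete.

The same chains control the Schwartz half-densities of~\cite{BK,KP}. These are
obtained by integration along the fibres of smooth charts of the stack, and the
charts may contain arbitrarily unstable bundles.

\begin{prop}\label{schwartz}
Let $S=\emptyset$ and $X(F)\ne\emptyset$. Let $U$ be an $F$-variety carrying a
family of rank two vector bundles on $X$, such that the map $\sigma:U\to\B_\pm$ is
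smooth. Let $f$ be a continuous compactly supported section of
$\sigma^*|K|^{1/2}\otimes|K_{U/\B}|$ on $U(F)$. Then its integrals along the fibres
satisfy
$$
\sigma_*|f|\le C\,\psi_\pm\qquad\hbox{almost everywhere on }\B^\circ(F).
$$
In particular $\sigma_*f\in\HH$, and in the odd case $\sigma_*f$ is essentially
bounded on $Y(F)$.
\end{prop}
We may assume that $f\ge0$ is supported near a point $u\in U(F)$. The variety
$C_n(\sigma(u))$ is a tower of projective lines, so its $F$-points are Zariski
dense. By Proposition~\ref{subm}, for a large $n$ of the right parity it contains
an $F$-point $c$ whose end $P_n$ is odd and lies in $\B^\circ$.

Let $U_n\to U$ be the family of chains starting at the points of $U$. Write $f$ as
the fibre integral of a continuous nonnegative section supported near $(u,c)$.
Near this point $U_n$ maps smoothly to the variety of chains with
$P_n\in\B^\circ$. Pushing the section forward and using~(\ref{iso}), we get a
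continuous compactly supported section of the pullback of $|K|^{1/2}$ by $P_n$. It
is bounded by $C\psi_-(P_n)$. Fubini's theorem gives $\sigma_*f\le C\,\He^n\psi_-$,
and it remains to iterate~(\ref{main}).

\section{Complex curves: the point of degeneracy and the Wronskian relation}

From now on $F=\C$. Fix a disc $\Delta\subset X\setminus S$ with coordinate $t$, and
normalize $\He_x$ for $x\in\Delta$ by the form $dt$. The Hecke operators are real,
so it suffices to consider real half-densities.

\begin{prop}\label{wronsk}
Let $\chi\in\HH$, and let $\phi$ be smooth with compact support in $\B^\circ$. Then
$$
G(w,z)=\langle\He_{w+z}\He_{w-z}\,\chi,\phi\rangle
$$
is a smooth function for $w\pm z\in\Delta$, and
\begin{equation}\label{W}
\dd_z\dd_{\bar z}G\big|_{z=0}=-2\pi^2\,\langle\chi,\phi\rangle .
\end{equation}
\end{prop}
We begin with a model integral. For a Schwartz function $f$ of the traceless matrix
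$A_0=\bigl(\begin{smallmatrix}a&b\\c&-a\end{smallmatrix}\bigr)$ put
$$
I_f(z)=\int_{a^2+bc=z^2}f\,\Bigl|\frac{da\wedge db}{b}\Bigr|_F
=\pi\int_{SU(2)}dk\int_{\C}
f\Bigl(k\begin{pmatrix}z&\tau\\0&-z\end{pmatrix}k^{-1}\Bigr)\,d^2\tau ,
$$
where $dk$ has total mass one. The second expression shows that $I_f$ is smooth in
$z$. We need a special case of Harish-Chandra's limit formula~\cite{HC},
\begin{equation}\label{HC}
\dd_z\dd_{\bar z}I_f(0)=-2\pi^2f(0).
\end{equation}
To check it, note that for $f$ vanishing near zero $I_f$ is a smooth function of
$z^2$, and the left side vanishes. So the left side is a distribution supported at
zero. It does not change under $f(A_0)\mapsto f(\lambda A_0)$, and hence it is a
multiple of $f(0)$. For $f=e^{-\tr A_0A_0^*}$ we have $I_f=\pi^2e^{-2|z|^2}$, which
fixes the constant.

Now let $\mathcal Q$ be the manifold of pairs $E_2\subset E_0$, where
$P_0\in\B^\circ$ and $E_0/E_2$ has length two and is supported in $\Delta$. Denote
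the divisor of $E_0/E_2$ by $D\in\Sym^2\Delta$. The map $(P_0,D)$ is proper on
$\mathcal Q$. Near any point, the pairs with a given $E_2$ can be written as
$$
E_0=(t-A)^{-1}E_2,\qquad A=w+A_0,\quad \tr A_0=0,
$$
in a suitable trivialization of $E_2$ on $\Delta$. The divisor $D$ consists of the
eigenvalues $w\pm z$ of $A$. Let $\Sigma\subset\mathcal Q$ be the locus $A_0=0$. It
has codimension three, and on it $P_2=P_0$. Outside $\Sigma$ the map
$(P_2,D):\mathcal Q\to\B\times\Sym^2\Delta$ is smooth.

Outside $\Sigma$, the space of two consecutive modifications is the double cover of
$\mathcal Q$ which orders the points of $D$. The isomorphism obtained by applying
(\ref{iso}) twice does not depend on this order, up to a sign that is irrelevant
for densities. So it descends to $\mathcal Q\setminus\Sigma$, and it extends across
$\Sigma$ by Hartogs' theorem. Thus
$$
G=\int_{\mathcal Q_D}\phi(P_0)\,\chi(P_2),
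$$
where $\mathcal Q_D$ is the fibre over $D$. Using a smooth cutoff equal to one near
$\Sigma$, split this integral as $G_{\rm far}+G_{\rm near}$.

The part $G_{\rm far}$ is a smooth function of $D$. To see this, lift the coordinate
vector fields of $\Sym^2\Delta$ to smooth sections of the relative tangent bundle
of $P_2:\mathcal Q\setminus\Sigma\to\B$, using a partition of unity. Their flows act
smoothly on the pullback of $K$ by $P_2$ and leave $\chi(P_2)$ unchanged. Use them
to transport the integral to a fixed fibre $\mathcal Q_D$. All derivatives then
fall on a smooth compactly supported factor. They are bounded by multiples of
$\phi_1(P_0)|\chi(P_2)|$ for a nonnegative test half-density $\phi_1$, and this is
integrable by Proposition~\ref{bounded}. Since $(w,z^2)$ are coordinates on
$\Sym^2\Delta$, the part $G_{\rm far}$ does not contribute to~(\ref{W}).

Near $\Sigma$ we have $P_2\in\B^\circ$. After a further partition of unity we can
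use $(P_2,A)$ as coordinates, and
$$
G_{\rm near}=\int\chi(P_2)\,I_{f(P_2,w,\cdot)}(z)
$$
with a smooth $f$, compactly supported in $(P_2,A_0)$. By~(\ref{HC}) it remains to
check that $f(P_2,w,0)=\phi(P_2)$. We do this on the cone $z=0$, parametrized by
$$
A_0=\tau\,n(s),\qquad n(s)=\begin{pmatrix}-s&1\\-s^2&s\end{pmatrix},
\qquad \frac{da\wedge db}{b}=-ds\wedge d\tau .
$$
Here $s$ labels the first modification of $P_2$, along the line spanned by $(1,s)$,
and $\tau$ labels the second. The value $\tau=0$ is the point of degeneracy, where
the second modification undoes the first. At this point the two isomorphisms
(\ref{iso}) compose to the identity, provided $T\otimes T'$ is trivialized
by~(\ref{pairing}). The vectors $\dd_s\in T$ and $\dd_\tau\in T'$ are represented by
the matrix unit $e_{21}$ and by $n(s)/(t-w)$. Their pairing is $\tr(e_{21}n(s))=1$.
Hence the density at $\tau=0$ is $\phi(P_2)\,|ds\wedge d\tau|_F$, as required.

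\begin{prop}\label{spectrum}
The operators $\He_x$ have no common kernel, and $\HH$ is an orthogonal sum of
finite-dimensional joint eigenspaces. Every joint eigenvalue $\beta$ is a smooth
real section of $|K_X|^{-1/2}$ on $X\setminus S$ and obeys
\begin{equation}\label{liouville}
\beta_x\beta_{\bar x}-\beta\,\beta_{x\bar x}=\pi^2 .
\end{equation}
There is a unique holomorphic projective connection (oper) $\dd_x^2-q$ on
$X\setminus S$ which annihilates $\beta$. Its projective monodromy is conjugate into
$PSL(2,\mathbb R)$.
\end{prop}
If $\He_x\chi=0$ for all $x$, then $G=0$ for every $\phi$, and~(\ref{W}) gives
$\chi=0$. The decomposition now follows from the spectral theorem for commuting
compact self-adjoint operators. For a joint eigenvector
$$
G=\beta(w+z)\,\beta(w-z)\,\langle\chi,\phi\rangle .
$$
By Proposition~\ref{wronsk} this is smooth, and it is not identically zero when
$\langle\chi,\phi\rangle\neq0$. So $\beta$ is smooth, and~(\ref{W})
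becomes~(\ref{liouville}).

Differentiating~(\ref{liouville}) gives
$\beta_{xx}\beta_{\bar x}=\beta\,\beta_{xx\bar x}$. The functions $\beta$ and
$\beta_{\bar x}$ have no common zero. Hence
$$
q=\frac{\beta_{xx}}{\beta}=\frac{\beta_{xx\bar x}}{\beta_{\bar x}}
$$
is smooth. It satisfies $\dd_{\bar x}q=0$ on the dense set $\beta\ne0$, so it is
holomorphic. The transformation law of $\beta$ makes $\dd_x^2-q$ a projective
connection. Being real, $\beta$ also solves the conjugate equation. Therefore
$\beta=\sum h_{ij}f_i\bar f_j$ locally, where $f_1,f_2$ are holomorphic solutions
with Wronskian one and $h$ is a constant Hermitian matrix. Equation~(\ref{liouville})
says that $\det h=-\pi^2$. Since $\beta$ is single-valued, the monodromy preserves a
Hermitian form of signature $(1,1)$.

\begin{prop}\label{norm}
Let $S=\emptyset$. Let $\beta_0$ be the section of $|K_X|^{-1/2}$ which equals
$\pi(1-|x|^2)$ in a uniformizing coordinate in the unit disc. Then $\beta_0$ is a
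joint eigenvalue, and $\|\He_x\|=\beta_0(x)$ for all $x$.
\end{prop}
The section $\beta_0$ solves~(\ref{liouville}). For any joint eigenvalue $\beta$ we
have, away from its zeros,
$$
\dd_x\dd_{\bar x}\log\frac{|\beta|}{\beta_0}=\pi^2\bigl(\beta_0^{-2}-\beta^{-2}\bigr).
$$
Evaluating this at a maximum of $|\beta|/\beta_0$ on the compact curve gives
$|\beta|\le\beta_0$. If $\beta$ is positive everywhere, evaluation at a minimum gives
$\beta=\beta_0$. So it suffices to find a positive eigenvalue.

The operators $\He_x$ preserve positivity, so
$\langle\He_x|\chi|,|\chi|\rangle\ge\langle\He_x\chi,\chi\rangle$. Hence the top
eigenspace of one of them is a finite-dimensional real subspace which is invariant
under all $\He_x$ and closed under $\chi\mapsto|\chi|$. Among the nonzero subspaces
with these properties choose one of least dimension. The top eigenspace of any
$\He_x$ on it has the same properties, so it is the whole subspace. We obtain a
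nonnegative joint eigenvector, and its eigenvalue satisfies $\beta\ge0$.
By~(\ref{liouville}), $\beta$ would change sign at any zero. Thus $\beta>0$.

\section{Conclusions}

On a curve of genus $g\ge2$ the Hecke operator for $PGL(2)$ is a product of two
bounded operators attached to the ends of a modification,
$$
\He_x\big|_{\HH_-}=\RR_+^*\,\RR_-\qquad(S=\emptyset).
$$
The bound comes from the inequality $\He_x^2\psi_-\le C_0\psi_-$ on the projective
moduli space of stable odd bundles. It implies that $\He_x$ is compact for any set
of parabolic points and any local field of characteristic zero. For complex curves
the degenerate chain gives the Wronskian relation, and with it the rest of the
compactness conjecture.

We have not proved that the common kernel is zero for $F\neq\C$. For $F=\C$ we have
not shown that every real oper occurs or that the spectrum is simple, and we have
not studied the opers near the parabolic points. Groups of higher rank also remain
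open. There a single modification can destabilize a bundle in many ways, and
Proposition~\ref{base} has to be replaced by a finer statement.

\end{document}
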